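\documentclass[11pt]{article}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{microtype}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\En}{\mathsf E}
\newcommand{\slope}{\operatorname{slope}}
\newcommand{\conv}{\operatorname{conv}}

\title{Antipodal Pairs and Rare Distances in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $P$ be a set of $n$ points in the plane, and call a distance determined
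by $P$ \emph{rare} if it occurs at most $n$ times.  The diameter is rare by
a theorem of Hopf and Pannwitz (1934).  Erd\H os and Pach asked whether a
second rare distance must exist, and whether the number of rare distances
tends to infinity with $n$.  We prove that there are at least
\[
  \sqrt n/(\log n)^{O(1)}
\]
rare distances.  This answers the second question, and the first for all
large $n$.  The bound follows from a sharp theorem on antipodal pairs: if
the $k$ largest distances occur on average at least $n/\log n$ times, where
$(\log n)^2\le k\le\sqrt n/(\log n)^{O(1)}$ and $n$ is large, then at least
$(n-3)/2$ distances are rare.  Equality holds only for a regular polygon
together with its center.
\end{abstract}

\section{Introduction}

We identify $\R^2$ with $\CC$.  The notation $X\lesssim Y$ means that
$X/Y$ is bounded above by an absolute constant, and $X\asymp Y$ means
$X\lesssim Y\lesssim X$.  A \emph{motion} is an orientation-preserving
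isometry of the plane.  A \emph{conic} is the zero set of a nonzero real
polynomial of degree at most two.

Let $P\subset\R^2$ have $n\ge2$ points, and let
\[
  \Delta(P)=\{d_1>d_2>\cdots\}
\]
be the set of distances between distinct points of $P$.  A distance in
$\Delta(P)$ is \emph{rare} if at most $n$ unordered pairs realize it.  Put
\[
  \cR(P):=\#\{\text{rare distances of }P\},
  \qquad
  \cA_k(P):=\#\bigl\{\{x,y\}\subset P:|x-y|\ge d_k\bigr\}.
\]
Since $|\Delta(P)|\gtrsim\sqrt n$ \cite{Erdos1946}, the distance $d_k$
exists for all the values of $k$ considered in our main theorem.

Hopf and Pannwitz \cite{HopfPannwitz} proved that the diameter $d_1$ is
rare.  Erd\H os conjectured that $\cR(P)\ge2$ whenever $n\ge5$, and
Erd\H os and Pach asked whether $\cR(P)$ must tend to infinity with $n$;
see \cite{Erdos1984,ErdosPach,ErdosFishburn} and
\cite[Problem 132]{Bloom}.  To our knowledge, no bound better than
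$\cR(P)\ge1$ was known for general large sets.

We approach this problem through antipodal pairs.  Korsky \cite{Korsky},
settling a conjecture of Steinerberger \cite{Steinerberger}, determined how
many close pairs are forced by a given number of pairs whose distance is
within $\eps$ of the diameter.  The count $\cA_k(P)$ is the exact
counterpart of the latter number, with closeness to the diameter measured
by rank.  We show that many such pairs force many rare distances.

\begin{theorem}[Antipodes force rare distances]\label{thm:main}
There are absolute constants $C$ and $n_0$ with the following property.
Let $P\subset\R^2$ have $n\ge n_0$ points, and suppose that
\begin{equation}
  \cA_k(P)\ge\frac{kn}{\log n}
  \quad\text{for some integer $k$ with}\quad
  (\log n)^2\le k\le\frac{\sqrt n}{(\log n)^C}.
  \label{eq:hypothesis}
\end{equation}
Then
\begin{equation}
  \cR(P)\ge\frac{n-3}{2}.
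  \label{eq:main}
\end{equation}
Equality holds if and only if $n\equiv1\pmod 6$ and $P$ consists of the
vertices and the center of a regular $(n-1)$-gon.
\end{theorem}

If the inequality for $\cA_k(P)$ fails, then most of $d_1,\ldots,d_k$ are
themselves rare.  We therefore obtain a bound for every set.

\begin{corollary}[The Erd\H os--Pach problem]\label{cor:main}
With the same constant $C$, every set $P$ of $n\ge2$ points in the plane
satisfies
\[
  \cR(P)\gtrsim\frac{\sqrt n}{(\log n)^C}.
\]
\end{corollary}

In particular, Erd\H os's conjecture holds for all sufficiently large $n$.
The threshold is very large, and we do not settle the remaining values of
$n$.

\subsection*{Sharpness}

Let $6$ divide $n-1$, and let $P$ be a regular $(n-1)$-gon with its center.
There are $(n-1)/2$ chord lengths, and the radius is one of them.  The
radius occurs $2(n-1)$ times, the diameter $(n-1)/2$ times, and every other
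distance $n-1$ times.  Hence \eqref{eq:hypothesis} holds for large $n$, and
$\cR(P)=(n-3)/2$.

Some hypothesis is needed in Theorem \ref{thm:main}, because the
$\sqrt n\times\sqrt n$ grid has only $O(n/\sqrt{\log n})$ distances
altogether \cite{Erdos1946}.  Thus the least possible value of $\cR(P)$
lies between $n^{1/2-o(1)}$ and $O(n/\sqrt{\log n})$.  We do not claim that
the exponent $1/2$ is optimal.

\subsection*{Idea of the proof}

Fewer than $n/2$ distances can occur more than $n$ times, so we may assume
that $|\Delta(P)|<n$.  We show that $P$ then lies on a bounded number of
concentric circles, apart possibly from their center.  In this outline we
ignore powers of $\log n$.

Consider the graph formed by the pairs counted in $\cA_k(P)$.  A typical
edge $xy$ lies in a complete bipartite subgraph whose sides have about
$\deg x$ and $\deg y$ vertices.  Only $k$ distances occur between the two
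sides, which forces
\[
  \deg x\cdot\deg y\lesssim k^2.
\]
The average degree is at least about $k$, so both degrees are about $k$.
Consequently about $n$ points of $P$ lie in half-planes containing only
about $k$ points.  These points can be arranged in about $n/k$ blocks of
size $k$ along a convex curve.

Distances between blocks are monotone, but we know nothing about the inside
of a block.  However, the bisector of two points meets only two stretches
of the curve.  So if the viewpoint is confined to a stretch with about
$n/k$ points, most points of another stretch are always seen in the same
order of distance.  For $k$ below $\sqrt n$, such a stretch still contains
many blocks.

An array of distances with this monotonicity and few values is rigid.
Three consecutive points give few possible triples of distances, and the
resulting coincidences produce either a conic with many points or many
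partial symmetries.  The symmetries must be largely rotations about one
center or largely translations, and convexity excludes translations.  We
use this argument twice, first to order the points inside the blocks and
then to find a circle containing about $n$ points.

Finally, we sort $P$ by distance from the center of this circle.  Different
pairs of radii give almost disjoint sets of distances.  This bounds the
number of radii and shows that almost every distance is rare.  The steps
fit together as follows:
\[
  \text{antipodes}
  \xrightarrow{\ \text{Section \ref{sec:staircase}}\ }
  \text{convex staircase}
  \xrightarrow{\ \text{Sections \ref{sec:arrays}, \ref{sec:circle}}\ }
  \text{heavy circle}
  \xrightarrow{\ \text{Section \ref{sec:main}}\ }
  \text{rare distances}.
\]

\subsection*{Related work}

Two equilateral triangles with a common side show that $\cR(P)=1$ is
possible for $n=4$.  Erd\H os and Fishburn \cite{ErdosFishburn} proved
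$\cR(P)\ge2$ for $n=5,6$.  The closest earlier work is that of Clemen,
Dumitrescu and Liu \cite{CDL}, who proved $\cR(P)\ge2$ for sets of at least
five points in convex position, and for sets whose two outer convex layers
are sufficiently small.  The second largest distance need not be rare:
Vesztergombi \cite{Vesztergombi} showed that the sharp bound for its
multiplicity is $3n/2$.

Korsky's theorem \cite{Korsky} states that in a subset of $\R^d$ of
diameter at most one, the number of ordered pairs at distance at most
$\eps$ is at least $c_d\eps^{(d-1)/2}$ times the number at distance at
least $1-\eps$.  The planar case was found independently by Dam\'asdi and
Ploscaru \cite{DamasdiPloscaru}.  We do not use this inequality, but
Proposition \ref{prop:shallow} follows an idea present in both proofs.
Korsky's biconvex Schur estimate converts a bound on all-one rectangles into
degree bounds, and Dam\'asdi and Ploscaru obtain such bounds by looking at
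neighbors on opposite sides of an edge.  Our rectangle bound comes from
Mathialagan's bipartite version \cite{Mathialagan} of the Guth--Katz
theorem \cite{GuthKatz}.

Blocks in convex position appear in the work of B\'ar\'any and Valtr
\cite{BaranyValtr}.  Pigeonholing the ranks of consecutive elements is a
device of Solymosi \cite{Solymosi}.  The study of distances through partial
symmetries is due to Elekes and Sharir \cite{ElekesSharir}.  The alternative
between a common center and translations goes back to Elekes \cite{Elekes},
and we use the quantitative form in \cite{PRRW}.  Section \ref{sec:main}
uses the method of Elekes, Nathanson and Ruzsa \cite{ENR}.  It is related
to the theorem of Sheffer, Zahl and de Zeeuw \cite{SZZ} that a set with
$o(n)$ distances has no heavy circle.  In our setting heavy circles do
occur, and exact multiplicities are needed.

\section{From Antipodal Pairs to Convex Staircases}\label{sec:staircase}

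For finite $A,B\subset\R^2$, write
$\Delta(A,B):=\{|a-b|:a\in A,\ b\in B\}$.  Mathialagan \cite{Mathialagan}
proved that
\begin{equation}
  |\Delta(A,B)|\gtrsim\frac{\sqrt{|A||B|}}{\log|B|}
  \qquad\text{whenever }2\le|A|\le|B|.
  \label{eq:bipartite}
\end{equation}
The following lemma supplies the sets to which we apply this bound.

\begin{lemma}[Three-vector inequality]\label{lem:vectors}
Let $u,v,v'$ be nonzero vectors whose arguments lie in an interval of
length $\pi/2$.  Suppose that $|u|\le|v|$, and that the argument of $u$ is
the smallest or the largest of the three, ties being allowed.  Then
\[
  |v+v'-u|\ge\min(|v|,|v'|).
\]
\end{lemma}

\begin{proof}
Rename $v,v'$ as $p,p'$, where $p$ makes the larger angle with $u$, and let
$c\in[0,1]$ be the cosine of that angle.  The angle between $p$ and $p'$ is
no larger.  Hence the component of $v+v'-u$ in the direction of $p$ is at
least
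\[
  |p|+c|p'|-c|u|
  =(1-c)|p|+c\bigl(|v|+|v'|-|u|\bigr)
  \ge(1-c)|p|+c|v'|.\qedhere
\]
\end{proof}

Call $x\in P$ \emph{$h$-shallow} if some closed half-plane with $x$ on its
boundary contains at most $h$ points of $P$.

\begin{proposition}[Many shallow points]\label{prop:shallow}
Let $n$ be sufficiently large, let $(\log n)^2\le k\le|\Delta(P)|$, and
suppose that $\cA_k(P)\ge kn/\log n$.  Then there is an integer
$h\asymp k(\log n)^3$ such that $\gtrsim n/(\log n)^4$ points of $P$ are
$h$-shallow.
\end{proposition}

\begin{proof}
Join two points of $P$ if their distance is at least $d_k$.  The resulting
graph has $e:=\cA_k(P)$ edges.

\emph{Discarding extreme edges.}
At each vertex $x$, divide the edges $xy$ into four classes according to
which of the intervals $[j\pi/2,(j+1)\pi/2)$ contains the argument of
$y-x$.  Put $b_x:=\lfloor(\deg x)/48\rfloor$.  In each class, mark the
$b_x$ longest edges, the $b_x$ edges of largest argument, and the $b_x$
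edges of smallest argument.  Ties are broken arbitrarily, and a class with
fewer than $b_x$ edges is marked entirely.  This marks at most
$\sum_x12b_x\le e/2$ edges.  Mark also the edges having an endpoint of
degree less than $e/(4n)$; there are at most $e/4$ of these.  At least
$e/4$ edges remain unmarked, and their endpoints have degree at least
\begin{equation}
  \frac e{4n}\ge\frac k{4\log n}\ge\frac{\log n}4.
  \label{eq:min-degree}
\end{equation}

\emph{The rectangle bound.}
Let $xy$ be unmarked.  At least $(\deg x)/48$ neighbors $y'$ of $x$,
counting $y$, have $y'-x$ in the same quadrant as $y-x$ and satisfy
$|y'-x|\ge|y-x|$.  For at least half of them, $y'-x$ lies weakly on one
fixed side of $y-x$.  Let $B$ be this set of neighbors.  Let $A$ be the set
of neighbors $x'$ of $y$ for which $y-x'$ lies in the same quadrant and
weakly on the same side.  Negation permutes the quadrants and preserves
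angular order.  Since $xy$ was not marked at $y$, it follows that
$|A|\ge(\deg y)/48$.

For $x'\in A$ and $y'\in B$ we have
\[
  y'-x'=(y'-x)+(y-x')-(y-x),
\]
so Lemma \ref{lem:vectors} gives $|y'-x'|\ge d_k$.  Thus
$|\Delta(A,B)|\le k$.  By \eqref{eq:min-degree}, both sets have at least
two elements, and \eqref{eq:bipartite} yields
\[
  \deg x\cdot\deg y\lesssim k^2(\log n)^2.
\]
Using \eqref{eq:min-degree} again, we see that both degrees are at most an
integer $h\asymp k(\log n)^3$ that does not depend on the edge.

\emph{Half-planes.}
Every $z\in P$ with $(z-y)\cdot(y-x)\ge0$ satisfies $|z-x|\ge|y-x|$ and is
therefore a neighbor of $x$.  Hence $y$ is $h$-shallow, and so is $x$ by
symmetry.  The unmarked edges have at least
$e/(4h)\gtrsim n/(\log n)^4$ distinct endpoints.
\end{proof}

A \emph{convex staircase} is a sequence of finite sets $B_1,\ldots,B_N$,
called \emph{blocks}, with two properties:
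\begin{enumerate}
\item[(i)] if $p\in B_i$ and $p'\in B_j$ with $i<j$, then both coordinates
of $p'-p$ are positive;
\item[(ii)] if also $p''\in B_l$ with $j<l$, then
$\slope(pp')<\slope(p'p'')$.
\end{enumerate}
Thus points chosen from different blocks lie on the graph of an increasing,
strictly convex function.  Merging consecutive blocks preserves both
properties.

\begin{lemma}[Extraction of a staircase]\label{lem:staircase}
If at least $m_0\ge64h$ points of $P$ are $h$-shallow, where $h$ is a
positive integer, then a rotated copy of $P$ contains a convex staircase
with $\gtrsim m_0/h$ blocks, each of exactly $8h$ points.
\end{lemma}

\begin{proof}
Choose a witnessing half-plane $H_x$ for each shallow point $x$.  Rotate so
that no two points share a coordinate and no $H_x$ has a boundary parallel
to an axis.  After a further rotation by a multiple of $\pi/2$, at least
$m_0/4$ of the half-planes $H_x$ lie below a boundary line of positive
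slope $s_x$.  Keep only the corresponding points.

Say that distinct points $x,x'$ \emph{conflict} if $x'\in H_x$ or
$x\in H_{x'}$.  On average a point has at most $2h$ conflicts, so at least
$m_0/8$ points have at most $4h$ conflicts each.  List these from left to
right.  If $x$ precedes $x'$, then they do not conflict precisely when
\begin{equation}
  s_x<\slope(xx')<s_{x'}.
  \label{eq:no-conflict}
\end{equation}
This relation is transitive: if $z$ is listed between $x$ and $x'$, then
$\slope(xx')$ is a weighted average of $\slope(xz)$ and $\slope(zx')$.
Consequently, every point listed between two conflicting points conflicts
with one of them, and there are fewer than $8h$ such points.

Cut the list into runs of length $8h$ and keep every other complete run.
Points of different retained runs satisfy \eqref{eq:no-conflict}, which
gives (i) and (ii).
\end{proof}

The \emph{additive energy} of a finite set $Y\subset\R^2$ is
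\[
  \En(Y):=\sum_{v\in\R^2}|Y\cap(Y+v)|^2.
\]

\begin{lemma}[Lines and translations]\label{lem:lines}
Consider a convex staircase whose blocks have at most $K$ points each.
\begin{enumerate}
\item[(a)] A line meets the convex hulls of at most two blocks.
\item[(b)] Every subset $Y$ of the union of the blocks satisfies
$\En(Y)\le10K|Y|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For points $p,p',p''$ from three blocks in increasing order, the
determinant $\det(p'-p,p''-p')$ is positive.  It is affine in each point,
so it stays positive on the three convex hulls.  This proves (a).

For (b), let $r_0(v)$ and $r_1(v)$ count the pairs $(y,y+v)\in Y^2$ that
lie in one block and in two different blocks, respectively.  Then
$r_0(v)\le|Y|$ and $\sum_vr_0(v)\le K|Y|$.  Two pairs with the same
difference cannot occupy four different blocks, since the slope of a chord
of a strictly convex graph increases when both endpoints move to the right.
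Hence every pair counted by $r_1(v)$ has an endpoint in one of two fixed
blocks, and $r_1(v)\le4K$.  Also $\sum_vr_1(v)\le|Y|^2$.  Therefore
\[
  \En(Y)\le2\sum_vr_0(v)^2+2\sum_vr_1(v)^2\le10K|Y|^2.\qedhere
\]
\end{proof}

\section{Monotone Distance Arrays}\label{sec:arrays}

We use two published bounds for motions.  The first is due to Guth and Katz
\cite[Section 2]{GuthKatz}: if $Y\subset\R^2$ is finite and
$2\le r\le|Y|$, then
\begin{equation}
  \#\{\text{motions }g:|Y\cap gY|\ge r\}\lesssim\frac{|Y|^3}{r^2}.
  \label{eq:rich-motions}
\end{equation}
For the second, identify the map $z\mapsto az+b$, where $a\ne0$, with the
point $(a,b)\in\CC^2$.  Let $F$ be a finite set of such maps, and let $M$
be the largest number of its elements on a complex line.  Petridis,
Roche-Newton, Rudnev and Warren \cite{PRRW} proved that
\begin{equation}
  \#\{(f_1,f_2,f_3,f_4)\in F^4:f_1^{-1}f_2=f_3^{-1}f_4\}
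  \lesssim M^{1/2}|F|^{5/2}.
  \label{eq:affine-energy}
\end{equation}
Their bound is $M_0^{1/2}|F|^{5/2}+M|F|^2$, where $M_0$ is the maximum over
the lines on which $a$ is constant.  It implies \eqref{eq:affine-energy}
because $M_0\le M\le|F|$.

We also need two elementary facts.

\begin{lemma}[Almost disjoint sets]\label{lem:overlap}
Let $S_1,\ldots,S_J$ be subsets of a set with at most $\sigma$ elements.
Suppose that $|S_i|\ge a>0$ for all $i$ and that
$|S_i\cap S_j|\le a^2/(2\sigma)$ for $i\ne j$.  Then
$\sum_i|S_i|\le2\sigma$.
\end{lemma}

\begin{proof}
Put $T:=\sum_i|S_i|\ge Ja$.  By Cauchy--Schwarz,
\[
  \frac{T^2}\sigma\le\sum_{i,j}|S_i\cap S_j|
  \le T+\frac{J^2a^2}{2\sigma}\le T+\frac{T^2}{2\sigma}.\qedhere
\]
\end{proof}

The next lemma is a weak form of the classical focal description of conics
associated with Ivory and Jacobi.

\begin{lemma}[Three equal distances]\label{lem:conic}
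Let $(x_1,x_2,x_3)$ and $(x_1',x_2',x_3')$ each consist of three distinct
points, and suppose that $|x_1-x_2|\ne|x_1'-x_2'|$.  Then one conic
contains all points $y$ for which some $y'$ satisfies
\begin{equation}
  |y-x_i|^2=|y'-x_i'|^2\qquad(i=1,2,3).
  \label{eq:three-distances}
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that the $x_i'$ are not collinear.  Subtracting the first
equation from the other two gives a nonsingular linear system for $y'$.
Its solution is $y'=Ty$ for an affine map $T$.  By the definition of $T$,
the polynomial
\[
  \Phi(y):=|y-x_i|^2-|Ty-x_i'|^2
\]
does not depend on $i$, and it vanishes at all the points in question.  If
$\Phi(x_1)$ were zero, then $i=1$ would give $Tx_1=x_1'$, and $i=2$ would
give $|x_1-x_2|=|x_1'-x_2'|$.  So $\Phi$ is not the zero polynomial.

Otherwise $x_3'=(1-\lambda)x_1'+\lambda x_2'$ with $\lambda\ne0,1$.  Put
$z:=(1-\lambda)x_1+\lambda x_2$.  Compare the identity
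\[
  (1-\lambda)|y-x_1|^2+\lambda|y-x_2|^2
  =|y-z|^2+\lambda(1-\lambda)|x_1-x_2|^2
\]
with its primed version.  Under \eqref{eq:three-distances} we obtain
\[
  |y-z|^2-|y-x_3|^2
  =\lambda(1-\lambda)\bigl(|x_1'-x_2'|^2-|x_1-x_2|^2\bigr)\ne0.
\]
This equation defines a line or the empty set.
\end{proof}

\begin{proposition}[Rigidity of monotone arrays]\label{prop:array}
Let $L\ge2$, let $Y\subset\R^2$ have $w$ points, and let
$X=\{x_1,\ldots,x_v\}$ with $v\ge w/2$.  Suppose that
$|\Delta(X,Y)|\le Lw$ and that
\[
  |x_1-y|<|x_2-y|<\cdots<|x_v-y|\qquad\text{for every }y\in Y.
\]
Then either some conic contains $\gtrsim w/L^{30}$ points of $Y$, or
$\En(Y)\gtrsim w^3/L^{30}$.
\end{proposition}

\begin{proof}
We may assume that $w/L^{30}$ exceeds a large constant, since otherwise any
conic through one point of $Y$ suffices.

\emph{Consecutive triples.}
Let $\rho(i,y)$ be the position of $|x_i-y|$ in the increasing list of the
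elements of $\Delta(X,Y)$.  For every $y\in Y$,
\[
  \sum_{i=1}^{v-2}\bigl(\rho(i+2,y)-\rho(i,y)\bigr)\le2Lw.
\]
The terms are positive, and there are at least $w/3$ of them.  Call $(i,y)$
\emph{tight} if its term is at most $24L$.  At least three quarters of all
pairs are tight.  Hence there is a set $I$ of at least $w/6$ indices, each
of which forms a tight pair with at least $w/2$ points of $Y$.  For
$i\in I$, put
\[
  S_i:=\bigl\{\bigl(\rho(i,y),\rho(i+1,y),\rho(i+2,y)\bigr):
  (i,y)\text{ is tight}\bigr\}.
\]
Two circles with different centers share at most two points, so
$|S_i|\ge w/4$.  All the $S_i$ lie in one set of at most
$\sigma:=Lw(24L)^2$ triples.

Suppose that some $i,j\in I$ with $|x_i-x_{i+1}|\ne|x_j-x_{j+1}|$ satisfy
$|S_i\cap S_j|>(w/4)^2/(2\sigma)$.  Then Lemma \ref{lem:conic} gives a
conic containing $\gtrsim w/L^3$ points of $Y$, and we are done.  If there
is no such pair, apply Lemma \ref{lem:overlap} with one index for each
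value of $|x_i-x_{i+1}|$.  It shows that there are $\lesssim L^3$ values.
Thus one value $\ell$ is shared by $s\gtrsim w/L^3$ indices $i\in I$.

\emph{Partial symmetries.}
For each of these indices, take the motion that sends $x_i$ to $0$ and
$x_{i+1}$ to $\ell$.  These $s$ motions are distinct; let $F$ be the set
they form.  Let $Z$ be the set of points $z$ such that $|z|$ and $|z-\ell|$
belong to $\Delta(X,Y)$ and have positions differing by at most $24L$.
Then $|Z|\lesssim L^2w$, and $|fY\cap Z|\ge w/2$ for every $f\in F$.  By
Cauchy--Schwarz, every $F'\subset F$ satisfies
\begin{equation}
  \sum_{f,f'\in F'}|fY\cap f'Y|
  \ge\frac{(|F'|w/2)^2}{|Z|}
  \gtrsim\frac{|F'|^2w}{L^2}.
  \label{eq:copies}
\end{equation}

Take $F'=F$.  Each term is at most $w$, so $\gtrsim s^2/L^2$ pairs $(f,f')$
satisfy $|Y\cap f^{-1}f'Y|\gtrsim w/L^2$.  By \eqref{eq:rich-motions}, their
quotients $f^{-1}f'$ take $\lesssim L^4w$ values.  By Cauchy--Schwarz
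again, the left side of \eqref{eq:affine-energy} is
\[
  \gtrsim\frac{s^4}{L^8w}\gtrsim\frac{s^3}{L^{11}}.
\]
It follows that some complex line contains a subset $F'\subset F$ of size
\[
  M\gtrsim s/L^{22}\gtrsim w/L^{25}.
\]
A line has an equation $a=a_0$ or $ap+b=p'$.  So either all members of $F'$
have the same linear part, or they all send a fixed point $p$ to a fixed
point $p'$.

\emph{Translations.}
In the first case, each $f^{-1}f'$ with $f,f'\in F'$ is a translation.  Let
$\nu(u)$ count the pairs that give the translation by $u$.  Then
$\nu(u)\le M$ and $\sum_u\nu(u)=M^2$.  By \eqref{eq:copies},
\[
  \frac{M^2w}{L^2}\lesssim\sum_u\nu(u)|Y\cap(Y+u)|
  \le M^{3/2}\En(Y)^{1/2}.
\]
Hence $\En(Y)\gtrsim Mw^2/L^4\gtrsim w^3/L^{29}$.

\emph{Rotations.}
In the second case, let $q$ be the largest number of points of $Y$ on a
circle centered at $p$.  The sum in \eqref{eq:copies} counts the solutions
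of $f(y)=f'(y')$ with $f,f'\in F'$ and $y,y'\in Y$.  Every solution has
$|y-p|=|y'-p|$.  If $y\ne p$, then $f,y,y'$ determine $f'$, because the
images of $p$ and $y'$ are known.  Therefore
\[
  \frac{M^2w}{L^2}\lesssim Mwq+M^2.
\]
Since $w/L^2$ is large, this gives $q\gtrsim M/L^2\gtrsim w/L^{27}$.
\end{proof}

\section{A Heavy Circle}\label{sec:circle}

An \emph{increasing chain} is a sequence of distinct points along which
both coordinates are nondecreasing.  If $p,p',p''$ is such a chain, then
$(p'-p)\cdot(p''-p')\ge0$, so
\begin{equation}
  |p-p''|>\max\bigl(|p-p'|,|p'-p''|\bigr).
  \label{eq:chain}
\end{equation}
We use the following case of a theorem of Pach and de Zeeuw \cite{PdZ}: any
$q\ge2$ points on a conic that contains no line and is not a circle
determine $\gtrsim q^{4/3}$ distances.

\begin{theorem}[Staircases with few distances]\label{thm:circle}
There is an absolute constant $C_1$ with the following property.  Let $S$
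be the union of a convex staircase with $N$ blocks of $K$ points each, and
put $m:=NK$.  If $L\ge2$,
\[
  |\Delta(S)|\le Lm,
  \qquad\text{and}\qquad
  N\ge L^{C_1}K,
\]
then some circle contains $\gtrsim m/L^{960}$ points of $S$.
\end{theorem}

\begin{proof}
We take $C_1$ to be large.  Since $L\ge2$, this makes $N/K$ exceed each of
the finitely many quantities $O(L^{O(1)})$ that arise below.

\emph{Windows.}
Put $W:=8K$.  Merge consecutive blocks in groups of $\lfloor N/(2W)\rfloor$
to obtain a convex staircase
\[
  X_1,\ldots,X_W,\ Y_1,\ldots,Y_W,
\]
discarding any blocks that are left over.  We call its members
\emph{windows}, and reserve the word block for the original staircase.  The
windows have a common size $w$, and
\[
  Ww\ge m/4,
  \qquad
  w\ge N/32\ge L^{C_1}K/32.
\]

If $a'<a$ and $b'>b$, then \eqref{eq:chain} shows that every element of
$\Delta(X_{a'},Y_{b'})$ exceeds every element of $\Delta(X_a,Y_b)$.  The
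sets $\Delta(X_a,Y_b)$ with a given value of $a+b$ are therefore disjoint,
and
\begin{equation}
  \frac1{W^2}\sum_{a,b}|\Delta(X_a,Y_b)|\le\frac{2Lm}W\le8Lw.
  \label{eq:average-distances}
\end{equation}

Call two points in one block of $X_a$ an \emph{unstable pair} for $(a,b)$
if their perpendicular bisector meets $\conv Y_b$.  Let $u(a,b)$ be the
number of these pairs.  The windows $X_a$ contain altogether at most
$WwK/2$ pairs lying in one block.  By Lemma \ref{lem:lines}(a), applied to
the windows, each pair is unstable for at most two values of $b$.  Thus
\begin{equation}
  \frac1{W^2}\sum_{a,b}u(a,b)\le\frac{wK}W=\frac w8.
  \label{eq:average-unstable}
\end{equation}
By \eqref{eq:average-distances} and \eqref{eq:average-unstable}, at least
half of all pairs $(a,b)$ satisfy
\begin{equation}
  |\Delta(X_a,Y_b)|\le32Lw
  \qquad\text{and}\qquad
  u(a,b)\le w/2.
  \label{eq:good-pair}
\end{equation}
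At least $W/2$ values of $b$ occur in such a pair.

\emph{A chain in each good window.}
Fix $(a,b)$ satisfying \eqref{eq:good-pair}, and delete from $X_a$ one
point of each unstable pair.  At least $w/2$ points remain.  Any two of
them have unequal distances from each $y\in Y_b$, and the order of the two
distances does not depend on $y$.  For points of one block, this holds
because their bisector misses $\conv Y_b$.  For points of different blocks,
it follows from \eqref{eq:chain}.

Proposition \ref{prop:array} now applies to the remaining points and $Y_b$,
with $32L$ in place of $L$.  By Lemma \ref{lem:lines}(b), its second
alternative would give $w\lesssim L^{30}K$, which is false.  Hence some
conic contains $\gtrsim w/L^{30}$ points of $Y_b$.

A conic is a union of $O(1)$ arcs along which both coordinates are
monotone.  An arc along which one coordinate is nondecreasing and the other
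is nonincreasing meets at most one block, by property (i).  These arcs
account for only $O(K)$ points.  One of the other arcs therefore contains
an increasing chain of $\gtrsim w/L^{30}$ points of $Y_b$.

\emph{The global chain.}
By property (i), the chains in different windows concatenate to an
increasing chain with $\gtrsim Ww/L^{30}\gtrsim m/L^{30}$ points.  After
dropping a point if necessary, divide it into a first half $X$ and a second
half $Y$, each of size $w'\gtrsim m/L^{30}$.  List $X$ in reverse order.
By \eqref{eq:chain}, Proposition \ref{prop:array} applies to $X$ and $Y$
with a parameter $L'\asymp L^{31}$.  Its second alternative would give
$w'\lesssim L^{930}K$ and hence $N\lesssim L^{960}$, which is false.  So
some conic contains
\[
  q\gtrsim w'/L^{930}\gtrsim m/L^{960}
\]
points of $S$.

If this conic contains a line, then it is a union of at most two lines, and
Lemma \ref{lem:lines}(a) gives $q\le4K$.  This again implies
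$N\lesssim L^{960}$.  If the conic contains no line and is not a circle,
then $q^{4/3}\lesssim Lm$ by the theorem of Pach and de Zeeuw.  This gives
$m\lesssim L^{3843}$, which is also false.  Hence the conic is a circle.
\end{proof}

\section{Concentric Circles and Proof of the Main Theorem}\label{sec:main}

Write $\TT:=\R/2\pi\mathbb Z$.  We use two standard results.  The
Szemer\'edi--Trotter theorem for curves \cite{Szekely,PachSharir} states
that $a$ points and $b$ simple curves, any two of which share at most one
point, have $\lesssim(ab)^{2/3}+a+b$ incidences.  The Pl\"unnecke--Ruzsa
inequality (see \cite{Petridis}) states that finite nonempty subsets of an
abelian group with $|A+B|\le\kappa|A|$ satisfy $|B+B-B|\le\kappa^3|A|$.

\begin{lemma}[Different pairs of radii]\label{lem:radii}
Let $r_1,r_2,r_3,r_4>0$, where the unordered pairs $\{r_1,r_2\}$ and
$\{r_3,r_4\}$ are different.  Let $U,V,A,B\subset\TT$ be finite, and
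suppose that
\[
  |A|,|B|\ge q,\qquad |U+A|,|V+B|\le M,\qquad 1\le q\le M\le q^2.
\]
Then the equation
\[
  |r_1-r_2e^{\mathrm i\theta}|=|r_3-r_4e^{\mathrm i\phi}|
\]
has $\lesssim M^{4/3}q^{-2/3}$ solutions $(\theta,\phi)\in U\times V$.
\end{lemma}

\begin{proof}
The equation reads $\cos\phi=\alpha+\beta\cos\theta$, where
\[
  \alpha=\frac{r_3^2+r_4^2-r_1^2-r_2^2}{2r_3r_4},
  \qquad
  \beta=\frac{r_1r_2}{r_3r_4}>0.
\]
The assumption on the radii means that $(\alpha,\beta)\ne(0,1)$.  Represent
angles in $(-\pi,\pi]$.  At most eight solutions have $\theta$ or $\phi$ in
$\{0,\pi\}$.  The solutions in $(0,\pi)^2$, if there are any, form the
graph of a smooth function $\phi(\theta)$ over an interval.
Differentiating twice gives
\[
  \phi''\sin^3\phi
  =\beta\bigl((1-\alpha^2-\beta^2)\cos\theta
    -\alpha\beta(1+\cos^2\theta)\bigr).
\]
The right side is a nonzero polynomial of degree at most two in
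$\cos\theta$.  Allowing for the signs of $\theta$ and $\phi$, the remaining
solutions therefore lie on at most twelve graphs of strictly convex or
strictly concave functions.

Let $\gamma$ be one of these graphs, and suppose that it contains $J$
points of $U\times V$.  Pass to subsets with $|A|=|B|=\lceil q\rceil$.  When
the representatives are added as real numbers, $U+A$ and $V+B$ have at most
$2M$ elements each.  Every translate $\gamma+(a,b)$ with $(a,b)\in A\times B$
contains at least $J$ points of $(U+A)\times(V+B)$.  By strict convexity or
concavity, two different translates share at most one point.  Hence
\[
  Jq^2\lesssim(M^2q^2)^{2/3}+M^2+q^2\lesssim(Mq)^{4/3},
\]
where the last step uses $q\le M\le q^2$.
\end{proof}

\begin{proposition}[A heavy circle forces rare distances]\label{prop:rare}
Let $P$ have $n$ points, with $n$ sufficiently large.  Suppose that
$|\Delta(P)|<n$ and that some circle contains at least $n^{9/10}$ points of
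$P$.  Then $\cR(P)\ge(n-3)/2$.  Equality is possible only if
$n\equiv1\pmod6$ and $P$ is a regular $(n-1)$-gon with its center.
\end{proposition}

\begin{proof}
Place the center of the circle at the origin.  Partition $P\setminus\{0\}$
into nonempty sets $P_1,\ldots,P_t$ lying on circles about the origin with
distinct radii $r_1,\ldots,r_t$.  Order them so that their sizes satisfy
$q_1\ge\cdots\ge q_t$, and put $q:=q_1\ge n^{9/10}$.  Let $A_i\subset\TT$
be the set of arguments of $P_i$, and put $\Delta_{ij}:=\Delta(P_i,P_j)$
for $i\le j$.  All these distance sets lie in $\Delta(P)\cup\{0\}$, which
has at most $n$ elements.  A distance between $P_i$ and $P_j$ determines
the difference of the arguments up to sign, so
\begin{equation}
  q_i\le|A_i-A_j|\le2|\Delta_{ij}|\le2n.
  \label{eq:differences}
\end{equation}

\emph{The number of circles.}
Let $t'$ be the number of indices with $q_i\ge q/16$.  Fix a point
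$p_j\in P_j$ for every $j$, and let $\theta_j$ be its argument.  For
$i\le t'$ and $i\le j\le t$, put
\[
  S_{ij}:=\Delta(P_i,\{p_j\}),
  \qquad\text{so that}\qquad
  |S_{ij}|\ge q_i/2\ge q/32.
\]
For two different pairs $(i,j)$ and $(i',j')$, apply Lemma \ref{lem:radii}
with
\[
  U=A_i-\theta_j,\quad A=-A_i,\quad
  V=A_{i'}-\theta_{j'},\quad B=-A_{i'},
\]
with $M=2n$, and with $q/16$ in place of $q$.  This is permitted by
\eqref{eq:differences}, and it gives
\[
  |S_{ij}\cap S_{i'j'}|\lesssim n^{4/3}q^{-2/3}
  \le n^{-1/15}\,\frac{q^2}n.
\]
For large $n$, Lemma \ref{lem:overlap} therefore applies with $a=q/32$ and
$\sigma=n$.  We obtain
\begin{equation}
  \sum_{i=1}^{t'}(t-i+1)q_i\le4n.
  \label{eq:radii-count}
\end{equation}
The first term gives $tq\le4n$.  The sets $P_i$ with $i>t'$ thus contain at
most $tq/16\le n/4$ points in total, and so $t'q\ge n/2$.  The whole sum in
\eqref{eq:radii-count} now gives
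\[
  (t')^2q/32\le4n\le8t'q.
\]
Hence $t'\le256$, $q\ge n/512$, and $t\le2048$.

\emph{At least two circles.}
Suppose that $t\ge2$, and put $\Theta:=A_1\cup\cdots\cup A_t$.  By
\eqref{eq:differences}, $|A_1-\Theta|\le2tn\lesssim|A_1|$.  The
Pl\"unnecke--Ruzsa inequality gives $|\Theta+\Theta-\Theta|\lesssim n$.
Lemma \ref{lem:radii}, with $U=V=\Theta-\Theta$ and $A=B=\Theta$, then
shows that
\[
  |\Delta_{ij}\cap\Delta_{i'j'}|\lesssim n^{2/3}
  \qquad\text{whenever }(i,j)\ne(i',j').
\]
Consider a positive distance that belongs to exactly one $\Delta_{ij}$ and
is not one of the radii.  Every point of $P$ is at this distance from at
most two others, so the distance is rare.  Since $t$ is bounded,
\eqref{eq:differences} yields
\begin{align*}
  \cR(P)
  &\ge\sum_{i\le j}|\Delta_{ij}|-O(n^{2/3})
  \ge\sum_{i\le j}\frac{q_i+q_j}4-O(n^{2/3})\\
  &\ge\frac{(t+1)(n-1)}4-O(n^{2/3})>\frac n2.
\end{align*}

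\emph{One circle.}
Now let $t=1$, so that $q\ge n-1$.  Put $D:=A_1-A_1$.  The set $P_1$ has
exactly $\lfloor|D|/2\rfloor$ chord lengths.  All of them are rare in $P$,
except possibly the radius, which is a chord length precisely when
$\pi/3\in D$.  If $\pi/3\notin D$, or if $|D|\ge q+2$, it follows that
\[
  \cR(P)\ge\frac{q-1}2>\frac{n-3}2.
\]

It remains to treat the case $\pi/3\in D$ and $|D|\le q+1$.  For
$a,a'\in A_1$, the sets $A_1-a$ and $A_1-a'$ lie in $D$ and so share at
least $q-1$ elements.  Thus $|A_1\cap(A_1+\delta)|\ge q-1$ for every
$\delta\in D$.  Consequently $A_1+\delta$ meets $A_1+\delta'$ for all
$\delta,\delta'\in D$, which means that $\delta-\delta'\in D$.  So $D$ is a
subgroup of $\TT$.  Its order is divisible by $6$, and
\[
  \cR(P)\ge\frac{|D|}2-1\ge\frac q2-1\ge\frac{n-3}2.
\]
Equality requires $|D|=q=n-1$.  Then $A_1$ is a coset of $D$, and the origin
belongs to $P$.
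\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C:=3C_1+6$, with $C_1$ as in Theorem \ref{thm:circle}, and let $n$ be
sufficiently large.  At most $\binom n2/(n+1)<n/2$ distances fail to be
rare.  If $|\Delta(P)|\ge n$, then $\cR(P)>n/2$, so we may assume that
$|\Delta(P)|<n$.

By Proposition \ref{prop:shallow} and Lemma \ref{lem:staircase}, after a
rotation $P$ contains a convex staircase with $N$ blocks of size $K$, where
\[
  K\lesssim k(\log n)^3,
  \qquad
  m:=NK\gtrsim\frac n{(\log n)^4}.
\]
Put $L:=(\log n)^5$.  The staircase determines fewer than $n\le Lm$
distances.  Moreover, the upper bound on $k$ in \eqref{eq:hypothesis} gives
\[
  \frac NK=\frac m{K^2}\gtrsim\frac n{k^2(\log n)^{10}}
  \ge(\log n)^{6C_1+2},
\]
so $N\ge L^{C_1}K$.  By Theorem \ref{thm:circle}, some circle contains
$\gtrsim m/L^{960}$ points of $P$, and this exceeds $n^{9/10}$.
Proposition \ref{prop:rare} now gives \eqref{eq:main} and the necessity of
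the condition for equality.  Its sufficiency was checked in the
introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For bounded $n$ it is enough that $\cR(P)\ge1$, which is the Hopf--Pannwitz
theorem.  For large $n$, put $k:=\lfloor\sqrt n/(\log n)^C\rfloor$.  If
$\cA_k(P)\ge kn/\log n$, then Theorem \ref{thm:main} gives
$\cR(P)\ge(n-3)/2$.  Otherwise fewer than $k/\log n$ of the distances
$d_1,\ldots,d_k$ occur more than $n$ times, and $\cR(P)\ge k/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaranyValtr}
I.~B\'ar\'any and P.~Valtr,
A positive fraction Erd\H os--Szekeres theorem,
\emph{Discrete Comput. Geom.} 19 (1998), 335--342.

\bibitem{Bloom}
T.~F. Bloom, \emph{Erd\H os Problems},
\url{https://www.erdosproblems.com/132}.

\bibitem{CDL}
F.~C. Clemen, A.~Dumitrescu and D.~Liu,
On multiplicities of interpoint distances,
arXiv:2505.04283 (2025).

\bibitem{DamasdiPloscaru}
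G.~Dam\'asdi and L.~Ploscaru,
Many antipodal pairs force many neighboring pairs,
arXiv:2608.02605 (2026).

\bibitem{Elekes}
G.~Elekes,
On linear combinatorics I,
\emph{Combinatorica} 17 (1997), 447--458.

\bibitem{ENR}
G.~Elekes, M.~B. Nathanson and I.~Z. Ruzsa,
Convexity and sumsets,
\emph{J. Number Theory} 83 (2000), 194--201.

\bibitem{ElekesSharir}
G.~Elekes and M.~Sharir,
Incidences in three dimensions and distinct distances in the plane,
\emph{Combin. Probab. Comput.} 20 (2011), 571--608.

\bibitem{Erdos1946}
P.~Erd\H os,
On sets of distances of $n$ points,
\emph{Amer. Math. Monthly} 53 (1946), 248--250.

\bibitem{Erdos1984}
P.~Erd\H os,
Some old and new problems in combinatorial geometry,
\emph{Ann. Discrete Math.} 20 (1984), 129--136.

\bibitem{ErdosFishburn}
P.~Erd\H os and P.~C. Fishburn,
Multiplicities of interpoint distances in finite planar sets,
\emph{Discrete Appl. Math.} 60 (1995), 141--147.

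\bibitem{ErdosPach}
P.~Erd\H os and J.~Pach,
Variations on the theme of repeated distances,
\emph{Combinatorica} 10 (1990), 261--269.

\bibitem{GuthKatz}
L.~Guth and N.~H. Katz,
On the Erd\H os distinct distances problem in the plane,
\emph{Ann. of Math.} 181 (2015), 155--190.

\bibitem{HopfPannwitz}
H.~Hopf and E.~Pannwitz,
Aufgabe Nr.~167,
\emph{Jahresber. Deutsch. Math.-Verein.} 43 (1934), 114.

\bibitem{Korsky}
S.~Korsky,
Sharp antipode--neighbor bounds in every dimension,
arXiv:2610.14037 (2026).

\bibitem{Mathialagan}
S.~Mathialagan,
On bipartite distinct distances in the plane,
\emph{Electron. J. Combin.} 28 (2021), no.~4.

\bibitem{PachSharir}
J.~Pach and M.~Sharir,
On the number of incidences between points and curves,
\emph{Combin. Probab. Comput.} 7 (1998), 121--127.

\bibitem{PdZ}
J.~Pach and F.~de Zeeuw,
Distinct distances on algebraic curves in the plane,
\emph{Combin. Probab. Comput.} 26 (2017), 99--117.

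\bibitem{Petridis}
G.~Petridis,
New proofs of Pl\"unnecke-type estimates for product sets in groups,
\emph{Combinatorica} 32 (2012), 721--733.

\bibitem{PRRW}
G.~Petridis, O.~Roche-Newton, M.~Rudnev and A.~Warren,
An energy bound in the affine group,
\emph{Int. Math. Res. Not.} (2022), no.~2, 1154--1172.

\bibitem{SZZ}
A.~Sheffer, J.~Zahl and F.~de Zeeuw,
Few distinct distances implies no heavy lines or circles,
\emph{Combinatorica} 36 (2016), 349--364.

\bibitem{Solymosi}
J.~Solymosi,
On the number of sums and products,
\emph{Bull. London Math. Soc.} 37 (2005), 491--494.

\bibitem{Steinerberger}
S.~Steinerberger,
Many antipodes implies many neighbors,
preprint (2025).

\bibitem{Szekely}
L.~A. Sz\'ekely,
Crossing numbers and hard Erd\H os problems in discrete geometry,
\emph{Combin. Probab. Comput.} 6 (1997), 353--358.

\bibitem{Vesztergombi}
K.~Vesztergombi,
On large distances in planar sets,
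\emph{Discrete Math.} 67 (1987), 191--198.

\end{thebibliography}

\end{document}
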